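\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathcal J}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The sharp Pleijel theorem in dimension two]{The sharp Pleijel theorem in dimension two:\\ a proof of Polterovich's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $j$-th Dirichlet or Neumann eigenfunction of a bounded planar domain with piecewise smooth Lipschitz boundary has at most $(2/\pi+o(1))j$ nodal domains. The same holds on compact surfaces. The constant is optimal and was conjectured by Polterovich. On every quadrilateral $\Omega$ we prove the exact bound $\lambda|\Omega|/(2\pi^2)$ for each Dirichlet eigenfunction with eigenvalue $\lambda$. No assumption is made on singular points. The proofs rest on an explicit pointwise divergence inequality for the Helmholtz equation.
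\end{abstract}
\maketitle

\section{Introduction}

Let $\lambda_1\le\lambda_2\le\cdots$ be the Laplace eigenvalues of a two-dimensional domain $\Omega$. Let $\phi_j$ be any real eigenfunction with eigenvalue $\lambda_j$, and let $N(\phi_j)$ be its number of nodal domains.

\subsection*{Previous results}
Courant's theorem gives $N(\phi_j)\le j$. For the planar Dirichlet problem, Pleijel \cite{Pl} proved
\[
\limsup_{j\to\infty}\frac{N(\phi_j)}{j}\le \frac{4}{j_{0,1}^2}=0.6916\ldots,
\]
where $j_{0,1}$ is the first positive zero of the Bessel function $J_0$. This was extended to manifolds in \cite{Pe,BM} and to the Neumann problem in \cite{Po,Le,DFV}. Motivated by \cite{BGS}, Polterovich \cite{Po} conjectured that for regular planar domains, with either boundary condition, the optimal constant is $2/\pi=0.6366\ldots$. This value is attained by the functions $\sin(l\pi x)\sin(l\pi y)$ on the unit square.

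As far as I know, the best general bounds are those of Bourgain \cite{Bo}, who lowered Pleijel's constant by $3\cdot10^{-9}$, and of Steinerberger \cite{St}, who lowered it by an unspecified amount. See \cite{Don,HS} for extensions. As noted in \cite{St}, the hexagonal tiling prevents arguments valid for arbitrary partitions from going below $0.67\ldots$. The conjecture is known in some cases where all eigenfunctions separate, such as irrational rectangles and the disc \cite{HH,Bob}. For the Dirichlet square, Jung \cite{Ju} proved
\[
N(\phi_j)/j\le 2/\pi+O(j^{-1/2})
\]
under the assumption that $\phi_j$ has no interior singular point, that is, no point where $\phi_j$ and $\nabla\phi_j$ both vanish.

\subsection*{New results}
We remove both the assumption on singular points and the restriction to the square. Call $\Omega$ \emph{regular} if it is a connected, relatively compact open subset of a smooth Riemannian surface, and $\partial\Omega$ is either empty, or is Lipschitz and consists of finitely many arcs that are smooth up to their endpoints. Corners of any angle in $(0,2\pi)$ are allowed. Rougher boundaries are not treated here.

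\begin{theorem}\label{thm:main}
Let $\Omega$ be regular, with Dirichlet or Neumann boundary conditions. For every choice of real eigenfunctions,
\[
\limsup_{j\to\infty}\frac{N(\phi_j)}{j}\le\frac2\pi .
\]
\end{theorem}

For polygons we obtain an inequality for each individual eigenfunction.

\begin{theorem}\label{thm:polygon}
Let $\Omega\subset\R^2$ be a simple polygon with $n$ sides, and let $u$ be a real Dirichlet eigenfunction with eigenvalue $\lambda$. Then
\[
N(u)\le\frac{\lambda|\Omega|}{2\pi^2}+\Big(\frac1\pi-\frac14\Big)(n-4).
\]
If $\Omega$ is a rectangle, equality holds if and only if the nodal domains form a grid of squares.
\end{theorem}

\begin{corollary}\label{cor:square}
Every real Dirichlet eigenfunction of the unit square satisfies
\[
N(\phi_j)\le\frac{\lambda_j}{2\pi^2}\le\Big(1+\sqrt{2j/\pi}\Big)^2 .
\]
\end{corollary}

For $n=4$, Theorem \ref{thm:polygon} extends the P\'olya--Szeg\H{o} inequality $\lambda_1|\Omega|\ge2\pi^2$ \cite{PS} to all eigenfunctions. For the first eigenfunction and $n\ne4$ it is weaker than the polygonal Faber--Krahn inequality; see \cite{Li} and the references there. That inequality does not apply to nodal domains, which in general have curved sides, and we do not use it.

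\subsection*{Method}
For a solution of $\Delta u+u=0$ we construct a vector field $W$ from the derivatives of $u$ of order at most three. It satisfies
\[
1+\dv W\ \ge\ \rho(\nabla\log|u|)\,\big(\det\nabla^2\log|u|\big)_+,
\qquad\text{where }\rho>0\text{ and }\int_{\R^2}\rho=2\pi^2 .
\]
The integral of the right side over a Dirichlet nodal domain is at least $2\pi^2$. The flux of $W$ cancels between neighbouring nodal domains, and this is where we use more than the partition.

Two known ideas enter. One is the Alexandrov--Bakelman--Pucci argument for the logarithm of an eigenfunction, as in Berestycki--Nirenberg--Varadhan \cite{BNV}; see also \cite{Ca}. The other is Dong's \cite{Dong} use of the Laplacian of $\log(u^2+2|\nabla u|^2)$. The new ingredient is the field $W$, which is designed to give equality for $u=\cos x+\cos y$.

\section{Auxiliary functions}

For $\psi\in[-\pi/2,\pi/2]$ put
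\[
s=\sin\psi,\qquad \kappa=\cos\psi,\qquad c=\tan(\psi/2),\qquad R=1+c^2,\qquad S=1-c^2 .
\]
A prime on a function of $\psi$ denotes $d/d\psi$. We use the following identities without comment:
\begin{gather*}
Rs=2c,\qquad R\kappa=S,\qquad R(1+\kappa)=2,\qquad cs=1-\kappa,\\
c\kappa=s-c,\qquad Ss=2c\kappa,\qquad c'=R/2,\qquad R'=cR .
\end{gather*}
Let $M=1-\pi/4$, so that $0<M<1/4$. Define
\begin{gather*}
m=\frac{c-\psi}{2},\qquad f=\frac{(M-\frac12)s-m}{\kappa^2},\qquad \alpha=f'+\frac R4,\\
K=R-2\alpha+2cf,\qquad \nu=M-c\kappa f+c\Big(m+\frac c2\Big)-cs\alpha .
\end{gather*}
Note that $m'=-S/4$.

\begin{lemma}\label{lem:aux}
These functions are smooth on $[-\pi/2,\pi/2]$. The functions $m,f$ are odd, and $\alpha,K,\nu$ are even. Moreover:
\begin{enumerate}
\item[(a)] $\kappa\alpha=M+2sf$ and $m=s\kappa\alpha-s/2-(1+s^2)f$;
\item[(b)] $|2f|\le M$ and $K>0$;
\item[(c)] $\int_0^{\pi/2}sK\,d\psi=\pi/4$;
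\item[(d)] $2(\kappa\nu)'=2sK-2sM-cR-\kappa\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The numerator $\kappa^2f$ vanishes at $\pm\pi/2$ by the choice of $M$. So does its derivative
\begin{equation}\label{eq:num}
(\kappa^2f)'=M\kappa-\kappa^2R/4 .
\end{equation}
This gives smoothness, and the parities are clear. Expanding \eqref{eq:num} gives the first identity in (a). Substituting it into the definition of $f$ gives the second.

(b) By parity we may take $\psi\ge0$. Regard $G=-2\kappa^2f$ as a function of $s\in[0,1]$. It vanishes at both endpoints, and
\[
\frac{dG}{ds}=\frac{\kappa}{1+\kappa}-2M
\]
is decreasing. Hence $G\ge0$, and also $G\ge(1-s)\big(2M-\frac\kappa{1+\kappa}\big)$. The function $M\kappa^2-G$ vanishes at $s=1$. Its $s$-derivative is
\[
2M(1-s)-\frac\kappa{1+\kappa}\le\frac{1-s}2-\frac\kappa2\le0 .
\]
Thus $0\le G\le M\kappa^2$, that is, $-M\le2f\le0$.

Next, $\kappa^3\alpha=M\kappa^2-sG\le M(1-s)^2+c\kappa(1-s)$. Put $b=\frac{\kappa}{1+s}=\frac{1-c}{1+c}\ge(1-c)^2$. Since $s\ge c$,
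\[
\alpha\le\frac{M\kappa}{(1+s)^2}+\frac c{1+s}\le Mb+\frac c{1+c}.
\]
Therefore
\[
K\ge(1-2M)b+c^2-Mc\ge\tfrac12(1-c)^2+c^2-\tfrac14\ge\tfrac1{12}.
\]

(c) Let $\Lambda=(2M-1)\kappa-2(1-\kappa)sf$. Using $(sf)'=\kappa f+s\alpha-c/2$ and $M=\kappa\alpha-2sf$, we get
\[
\Lambda'=2c-2s\alpha+2(1-\kappa)f=sK .
\]
By (a), $f(\pi/2)=-M/2$. Hence $\Lambda(\pi/2)-\Lambda(0)=1-M=\pi/4$.

(d) Substitute $\kappa^2f=(M-\frac12)s-m$ and $\kappa\alpha=M+2sf$ into $\kappa\nu$. This gives
\[
\kappa\nu=\Lambda+M\kappa+1-2M+\tfrac12(c^2\kappa-s\psi).
\]
Now differentiate, using $c^2\kappa=1-\kappa-c^2$.
\end{proof}

For $p\in\R^2$ define
\[
\rho(p)=\frac{8K(\psi_p)}{(1+|p|^2)^2},\qquad \psi_p=\arccos\frac{|p|^2}{1+|p|^2}.
\]
The function $\rho$ is smooth, radial and positive. By Lemma \ref{lem:aux}(c),
\begin{equation}\label{eq:mass}
\int_{\R^2}\rho(p)\,dp=8\pi\int_0^{\pi/2}sK\,d\psi=2\pi^2 .
\end{equation}

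\section{The pointwise inequality}\label{sec:pointwise}

In this section $u$ is a real solution of $\Delta u+u=0$ in an open subset of $\R^2$. Write
\[
\partial=\partial_x-i\partial_y,\qquad\bar\partial=\partial_x+i\partial_y,\qquad u_j=\partial^ju .
\]
Then $\Delta=\bar\partial\partial$, and $\bar\partial u_j=-u_{j-1}$ for $j\ge1$. We identify a vector field $(V_1,V_2)$ with the function $V_1-iV_2$. Thus $\nabla h=\partial h$ for real $h$, $\dv V=\re\bar\partial V$, and $\ip VX=\re V\bar X$. Put
\[
q_0=u^2+|u_1|^2,\qquad q=u^2+2|u_1|^2,\qquad Q=q+|u_2|^2 .
\]
On $\{q>0\}$ define
\[
\psi=2\arctan\frac u{\sqrt q},\qquad v=\log q_0,\qquad t=\frac Q{2q}.
\]
All functions of Section 2 are now evaluated at this $\psi$. In particular $c=u/\sqrt q$, $\kappa=|u_1|^2/q_0$ and $q_0=Rq/2$. Define two real functions and three vector fields by
\begin{gather*}
\zeta=\frac1t\Big(s+\frac{2\re(u_2\bar u_1^2)}{Rq^{3/2}}\Big),\qquad z=\zeta-s,\\
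A=\nabla\psi,\qquad B=\nabla v,\qquad E=A+cB .
\end{gather*}
Our vector field is
\begin{equation}\label{eq:W}
\begin{split}
W&=M\nabla\log Q+U,\\
U&=-f\nabla\zeta-\zeta\Big[\Big(cf+\frac R4\Big)A+(f+c\alpha)B\Big]+\Big(2f+m+\frac c2\Big)E .
\end{split}
\end{equation}
It is smooth on $\{q>0\}$. Its construction commutes with isometries of the plane. It is unchanged under $u\mapsto-u$, since $\psi,\zeta,A,E$ change sign while $Q,B$ do not.

Finally, put
\[
H=-\nabla^2\log|u|,\qquad \J=\rho(\nabla\log|u|)\,(\det H)_+\qquad\text{on }\{u\ne0\},
\]
and $\J=0$ on $\{u=0\}$.

\begin{proposition}\label{prop:key}
On $\{q>0\}$,
\begin{equation}\label{eq:key}
1+\dv W\ \ge\ Kt(z+s)^2\ \ge\ 4Kt\,(sz)_+\ =\ \J .
\end{equation}
\end{proposition}

\begin{proof}
The field $W$ is a function of $(u,u_1,u_2,u_3)$ that is complex affine in $u_3$. Since $\bar\partial u_3=-u_2$, the first three expressions in \eqref{eq:key} are continuous functions of $(u,u_1,u_2,u_3)$ on $\{q>0\}$. So is $\J$ on $\{u\ne0\}$, and the last equality is trivial where $u=0$. Every value of $(u,u_1,u_2,u_3)\in\R\times\mathbb C^3$ is attained at the origin by a combination of the solutions $J_l(r)\cos l\vartheta$ and $J_l(r)\sin l\vartheta$, $0\le l\le3$. It therefore suffices to prove \eqref{eq:key} for a dense set of values. We assume $u_1\ne0$.

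\smallskip
\emph{Step 1: structure equations.}
Put $e=u_1/\sqrt q$ and $k=u_2\bar u_1/(u_1\sqrt q)$. Then
\[
|e|^2=S/2,\qquad 2t=1+|k|^2,\qquad Rtz=S\re k+c(1-|k|^2).
\]
From $\partial q=2u_2\bar u_1$ and $\partial q_0=uu_1+u_2\bar u_1$ we get
\begin{equation}\label{eq:AB}
A=\frac2R\,e(1-ck),\qquad B=\frac2R\,e(c+k),\qquad E=2e .
\end{equation}
Consequently
\begin{equation}\label{eq:gram}
|A|^2=2-2st(c+z),\qquad \ip AB=2\kappa tz,\qquad |A|^2+|B|^2=4\kappa t .
\end{equation}
Let $\beta=|uu_2-u_1^2|/q_0$. We have $\Delta q_0=|u_2|^2-u^2$ and
\[
|uu_2-u_1^2|^2+|uu_1+u_2\bar u_1|^2=q_0(|u_1|^2+|u_2|^2).
\]
It follows that
\begin{equation}\label{eq:dong}
Q/q_0=1+\beta^2+|\nabla v|^2,\qquad \Delta v=\beta^2-1 .
\end{equation}
Also $\beta^2=|2ck-S|^2/R^2=1-2stz$, and $\dv E=-2c-S\re k=-Rt(z+s)$. Since $A=E-cB$, we obtain
\begin{equation}\label{eq:div}
\dv B=-2stz,\qquad \dv(hB)=2tz(\kappa h)',\qquad \dv A=-2t(c+\kappa z),
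\end{equation}
where $h$ is any smooth function of $\psi$.

Where $u\ne0$, put $p=\nabla\log|u|$. Then
\[
4\det H=(\Delta\log|u|)^2-\big|\partial^2\log|u|\big|^2=(1+|p|^2)^2(1-\beta^2).
\]
Since $\psi_p=|\psi|$, this gives $\J=4Kt(sz)_+$. The middle inequality in \eqref{eq:key} follows from $K>0$. It remains to prove the first inequality.

\smallskip
\emph{Step 2: two divergence-free fields.}
By \eqref{eq:gram}, $|A\pm B|^2=4\kappa t(1\pm z)$. Thus $|z|\le1$. By \eqref{eq:AB}, for given $(u,u_1)$ equality holds for only two values of $u_2$. So we may assume $|z|<1$.

If $X$ is a nonvanishing gradient field, then $\bar\partial X=\dv X$ is real. Hence, locally,
\[
\nabla\log|X|-\frac{\dv X}{|X|^2}X=\partial\log|X|-\partial\log\bar X=i\,\partial\arg X ,
\]
and this field is divergence-free. Taking $X=A\pm B$ gives the divergence-free fields
\[
Z_\pm=\frac12\nabla\log\big(\kappa t(1\pm z)\big)+\frac{c+(\kappa\pm s)z}{2\kappa(1\pm z)}(A\pm B).
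\]
They satisfy
\begin{align*}
(1-z^2)(Z_--Z_+)&=-\nabla z+z(z-c)A-\frac{c+\kappa z-sz^2}{\kappa}B,\\
(1+z)Z_++(1-z)Z_-&=\nabla\log(\kappa t)+\frac{c+\kappa z}\kappa A+\frac{sz}\kappa B .
\end{align*}
Define
\[
\Gamma=Z_--Z_++A+\frac s\kappa B,\qquad Y=(1-cz)A+(c-z)B .
\]
Observe that $\nabla\log(\kappa t)+(c/\kappa)A=\nabla\log(t/R)$ and $t/R=Q/(4q_0)$. The two identities above and \eqref{eq:div} therefore give
\begin{equation}\label{eq:Gamma}
\nabla z=Y-(1-z^2)\Gamma,\qquad \nabla\log Q=B-z\Gamma+Z_++Z_-,\qquad \dv\Gamma=-2ct .
\end{equation}
From \eqref{eq:gram} we compute
\begin{equation}\label{eq:Y}
\begin{aligned}
\ip YA&=2(1-cz)-2t\big[cs+c\kappa z+(1-2cs)z^2\big],\\
\ip YB&=2(z-c)+2t\big[s-\kappa z-(s+c\kappa)z^2\big],\\
\ip YE&=2S\big(1-tz(z+s)\big),\\
|Y|^2&=2S(1-z^2)(1-2stz),\qquad |E|^2=2S .
\end{aligned}
\end{equation}

\smallskip
\emph{Step 3: completing the square.}
Put
\[
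F=-Mz+(1-z^2)f,\qquad a=-\partial_zF=M+2fz .
\]
By Lemma \ref{lem:aux}(b), $a>0$. Insert \eqref{eq:Gamma} and $\nabla\zeta=\nabla z+\kappa A$ into \eqref{eq:W}. The result is
\[
W=M(Z_++Z_-)+F\,\Gamma+\Big(m-\frac R4z\Big)A+(\nu-c\alpha z)B .
\]
The coefficients depend only on $(\psi,z)$. We take the divergence by the chain rule, using $\frac R4A+c\alpha B=\alpha E-f'A$:
\[
\dv W=\big\langle Y-(1-z^2)\Gamma,\ -a\Gamma-\alpha E+f'A\big\rangle+(1-z^2)f'\ip A\Gamma+\mathcal R,
\]
where, by \eqref{eq:div} and \eqref{eq:Gamma},
\[
\mathcal R=-2ctF-\frac{S+cRz}4|A|^2-t\Big(2m-\frac R2z\Big)(c+\kappa z)+2tz\big[(\kappa\nu)'-(c\kappa\alpha)'z\big].
\]
The two terms containing $f'\ip A\Gamma$ cancel. Completing the square in $\Gamma$ gives
\begin{align*}
\dv W={}&a(1-z^2)\Big|\Gamma-\frac{Y}{2(1-z^2)}+\frac{\alpha E}{2a}\Big|^2\\
&-\frac{a|Y|^2}{4(1-z^2)}-\frac{(1-z^2)\alpha^2|E|^2}{4a}-\frac\alpha2\ip YE+f'\ip YA+\mathcal R .
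\end{align*}
Drop the square and insert \eqref{eq:gram} and \eqref{eq:Y}. We obtain $1+\dv W\ge P_0+tP_1$, where
\begin{align*}
P_0={}&1-\frac S2\Big(a+\frac{(1-z^2)\alpha^2}a\Big)-S\alpha+2f'(1-cz)-\frac{S+cRz}2,\\
P_1={}&Ssza+S\alpha z(z+s)-2f'\big[cs+c\kappa z+(1-2cs)z^2\big]-2cF\\
&+\frac s2(S+cRz)(c+z)-\Big(2m-\frac R2z\Big)(c+\kappa z)+2(\kappa\nu)'z-2(c\kappa\alpha)'z^2 .
\end{align*}

\smallskip
\emph{Step 4: $P_0\ge0$.}
Since $f'=\alpha-R/4$ and $(1-sz)^2-\kappa^2(1-z^2)=(z-s)^2$,
\begin{align*}
P_0&=\frac R2\Big[2\alpha(1-sz)-\kappa a-\frac{\kappa(1-z^2)\alpha^2}a\Big]\\
&=\frac R{2\kappa a}\Big[\alpha^2(z-s)^2-\big(\kappa a-\alpha(1-sz)\big)^2\Big].
\end{align*}
By Lemma \ref{lem:aux}(a), $a=\kappa\alpha+2f(z-s)$. Hence $\kappa a-\alpha(1-sz)=(z-s)(2\kappa f+s\alpha)$. Moreover
\[
\alpha^2-(2\kappa f+s\alpha)^2=(\kappa\alpha-2sf)^2-4f^2=M^2-4f^2 .
\]
By Lemma \ref{lem:aux}(b),
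\[
P_0=\frac{R\,(M^2-4f^2)}{2\kappa a}\,(z-s)^2\ge0 .
\]

\smallskip
\emph{Step 5: $P_1=K(z+s)^2$.}
The function $P_1$ is a quadratic polynomial in $z$, and we compute its three coefficients. By Lemma \ref{lem:aux}(a), $2(c\kappa\alpha)'=S\alpha+4c\kappa f+4csf'$. So the coefficient of $z^2$ is
\[
2Ssf+S\alpha-2f'(1-2cs)+2cf+c^2+\frac S2-2(c\kappa\alpha)'=\frac R2-2f'+2cf=K .
\]
The coefficient of $z$ is
\[
SsM+Ss\alpha-2c\kappa f'+2cM+c\kappa+c^3-2m\kappa+\frac{cR}2+2(\kappa\nu)'
=2sM+cR+\kappa\psi+2(\kappa\nu)' .
\]
This equals $2sK$ by Lemma \ref{lem:aux}(d). By the formula for $m$ in Lemma \ref{lem:aux}(a), the constant term is
\[
-2csf'-2cf+\frac{csS}2-2cm=2cs-2s^2\alpha+2cs^2f=s^2K .
\]
This completes the proof.
\end{proof}

We also need bounds for $U$. Put $\sigma=|u_3|\sqrt q/Q$.

\begin{lemma}\label{lem:symbol}
As a function of $(u,u_1,u_2,u_3)$, the field $U$ satisfies
\[
|U|\le C(1+\sigma),\qquad \Big|\frac{\partial U}{\partial u_2}\Big|+\Big|\frac{\partial U}{\partial u_3}\Big|\le\frac{C(1+\sigma)}{\sqrt Q},
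\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The pair $(c,e)=(u,u_1)/\sqrt q$ lies on the compact surface $c^2+2|e|^2=1$. Put $w=u_2/\sqrt q$. Say that a smooth function of $(c,e,w)$ has order $d$ if each of its derivatives involving $l$ differentiations in $w,\bar w$ is $O((1+|w|)^{d-l})$. Then
\[
\zeta=\frac{2s+4\re(w\bar e^2)/R}{1+|w|^2}
\]
has order $-1$. The fields $A,B$ have order $1$, and $E=2e$ has order $0$. Furthermore,
\begin{gather*}
\partial c=e-cw\bar e,\qquad \partial e=(1-|e|^2)w,\qquad \partial\bar e=-c-w\bar e^2,\\
\partial w=u_3/\sqrt q-w^2\bar e,\qquad \partial\bar w=-(1+|w|^2)\bar e .
\end{gather*}
Hence $U=U^{(0)}+U^{(-2)}u_3/\sqrt q$, where $U^{(d)}$ has order $d$. Since $1+|w|^2=Q/q$, the bounds follow.
\end{proof}

Finally we record the behaviour at exceptional points. Let $r$ be the distance to a point $x$. Suppose that in a disc or sector centred at $x$, the function $u$ is a nonzero homogeneous harmonic function of degree $\gamma>0$, $\gamma\ne1$, plus a remainder whose derivatives of order $l\le3$ are $o(r^{\gamma-l})$. Then $q\asymp r^{2\gamma-2}$, $Q\sim Cr^{2\gamma-4}$ with $C>0$, and $u_3=O(r^{\gamma-3})$. So $\sigma=O(1)$, and
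\begin{equation}\label{eq:local}
U=O(1),\qquad \partial_r\log Q=\frac{2\gamma-4+o(1)}r\qquad(r\to0).
\end{equation}
By Taylor expansion this applies at every interior zero of $q$, with an integer $\gamma\ge2$. In particular these zeros are isolated.

\section{Polygons}

\begin{proof}[Proof of Theorem \ref{thm:polygon}]
Rescale so that $\lambda=1$. Let $D$ be a nodal domain and $p\in\R^2$. The function $|u(x)|\exp(-p\cdot x)$ vanishes on $\partial D$, so it has a maximum in $D$. At that point $\nabla\log|u|=p$ and $H\ge0$. Thus $\nabla\log|u|$ maps $D\cap\{H\ge0\}$ onto $\R^2$. The area formula and \eqref{eq:mass} give
\begin{equation}\label{eq:abp}
\int_D\J\ge2\pi^2 .
\end{equation}

Across each open side, $u$ extends by odd reflection. By the invariance properties of $W$, the extended field is symmetric under this reflection. So $W$ is tangent to the side wherever $q>0$.

Let $\Sigma$ consist of the vertices and of the other points of $\overline\Omega$ where $q=0$. For $x\in\Sigma$, let $\theta_x$ be the angle of $\Omega$ at $x$. This is $2\pi$ at an interior point and $\pi$ on an open side. At these two kinds of points, \eqref{eq:local} holds with $\gamma_x\ge2$. Near a vertex,
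\[
u=\sum_{l\ge1}b_l\,J_{l\pi/\theta_x}(r)\sin(l\pi\vartheta/\theta_x).
\]
So \eqref{eq:local} holds there with $\gamma_x=l\pi/\theta_x\ne1$, where $l$ is the first index with $b_l\ne0$. It follows that $\Sigma$ is finite.

Integrate \eqref{eq:key} over $\Omega$ with small discs around $\Sigma$ removed, and let their radii tend to zero. By \eqref{eq:local} and \eqref{eq:abp},
\begin{equation}\label{eq:poly}
|\Omega|-M\sum_{x\in\Sigma}\theta_x(2\gamma_x-4)\ \ge\ \int_\Omega Kt(z+s)^2\ \ge\ \int_\Omega\J\ \ge\ 2\pi^2N(u).
\end{equation}
The vertices contribute at least $\sum(2\pi-4\theta_x)=2\pi(4-n)$ to the sum, and the other terms are nonnegative. Since $M/\pi=1/\pi-1/4$, the inequality follows.

Now let $\Omega$ be a rectangle and suppose that equality holds. Then every $\gamma_x$ equals $2$, and $z=s$ on the nonempty open set $\{sz>0\}$. The equation $z=s$ is equivalent to
\[
\re(u_2\bar u_1^2)=u|u_2|^2 .
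\]
By analyticity this holds throughout $\Omega$. At a regular point of the nodal set it says that the nodal curve has zero curvature. By analyticity again, the nodal set is a union of chords of $\Omega$. Since every $\gamma_x$ is $2$, these chords avoid the vertices and meet the sides at right angles. Hence the nodal domains form a grid of rectangles. Each of them has first Dirichlet eigenvalue $1$, so its area is at least $2\pi^2$, with equality exactly for a square. This proves the equality statement in both directions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:square}]
The first inequality is Theorem \ref{thm:polygon}. Consider the unit lattice squares whose upper right corners have positive coordinates and norm less than $\sqrt{\lambda_j}/\pi$. There are fewer than $j$ of them, and they cover the open quarter disc of radius $\sqrt{\lambda_j}/\pi-\sqrt2$. Hence $\frac\pi4(\sqrt{\lambda_j}/\pi-\sqrt2)^2\le j$, which is the second inequality.
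\end{proof}

\section{Regular domains and surfaces}

Let $\Omega$ be regular, with metric $g$ and area $|\Omega|$. Let $u$ be a real Dirichlet or Neumann eigenfunction with large eigenvalue $\lambda$. Unless stated otherwise, derivatives, distances and integrals now refer to the metric $\lambda g$. Thus $\Delta u+u=0$, the total area is $\lambda|\Omega|$, and the Gauss curvature $\mathsf k$ and its gradient are $O(\lambda^{-1})$. Constants are independent of $u$ and $\lambda$ unless indicated.

We use the following standard facts. The function $u$ is continuous on $\overline\Omega$ and smooth up to the boundary away from the corners. At each interior zero it vanishes to finite order, and its leading Taylor term is a harmonic polynomial \cite{Ch}.

\subsection{The effect of curvature}
In a local orthonormal frame $\mathbf e_1,\mathbf e_2$, put $\xi=\mathbf e_1-i\mathbf e_2$ and $u_j=\nabla^ju(\xi,\dots,\xi)$. Define $q_0,q,Q,v,\beta,\sigma$ and $U$ as the same functions of $(u,u_1,u_2,u_3)$ as in the plane. They do not depend on the frame, because the planar construction commutes with rotations and reflections. Define $H$ and $\J$ using the covariant Hessian. Then $\J$ is also the same function of $(u,u_1,u_2)$ as in the plane. The estimates \eqref{eq:local} remain valid at the interior zeros of $q$, and $v,\log Q\in W^{1,1}_{\rm loc}(\Omega)$.

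\begin{lemma}\label{lem:curved}
On $\Omega\cap\{q>0\}$,
\begin{gather}
1+M\Delta\log Q+\dv U\ge\J-C\lambda^{-1}(1+\sigma),\label{eq:c1}\\
\Delta\log Q\ge\tfrac12\sigma^2-C,\label{eq:c2}\\
\Delta v\ge\beta^2-2,\qquad Q/q_0=1+\beta^2+|\nabla v|^2 .\label{eq:c3}
\end{gather}
\end{lemma}

\begin{proof}
We compute at a point, in a frame whose connection form vanishes there. By the Ricci identity, the only differentiation rules that change are
\[
\bar\partial u_2=-u_1+2\mathsf ku_1,\qquad \bar\partial u_3=-u_2+O(\lambda^{-1}\sqrt Q),
\]
and their conjugates. By Lemma \ref{lem:symbol}, $\dv U$ differs from its planar expression by $O(\lambda^{-1}(1+\sigma))$. The same is true of $\Delta\log Q=\Delta Q/Q-|\partial Q|^2/Q^2$, because
\[
\partial Q=u_3\bar u_2+(1+2\mathsf k)u_2\bar u_1,\qquad \Delta Q=|u_3|^2-|u_1|^2+O(\lambda^{-1}Q).
\]
Proposition \ref{prop:key} holds for all values of $(u,u_1,u_2,u_3)$ with $q>0$, so \eqref{eq:c1} follows. The last display also shows that the planar expression for $\Delta\log Q$ is at least $\sigma^2-2\sigma-1$. This gives \eqref{eq:c2}. The first identity in \eqref{eq:dong} is unchanged, and the second acquires the term $2\mathsf k|u_1|^2/q_0$. This gives \eqref{eq:c3}.
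\end{proof}

\subsection{The flux near the boundary}
Fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$, independent of $\lambda$. Then $|\nabla\chi|\le C_\chi\lambda^{-1/2}$ and $|\Delta(\chi^2)|\le C_\chi\lambda^{-1}$.

\begin{lemma}\label{lem:flux}
We have
\[
I:=\int\log Q\;\Delta(\chi^2)\le2\int(1-\chi^2)+C_\chi\sqrt\lambda .
\]
\end{lemma}

\begin{proof}
Let $\Psi:\R\to[0,\infty)$ be smooth and convex, zero near $-\infty$, with $\Psi'\le1$. Let $\varphi$ be smooth, with $0\le\varphi\le1$ and $\varphi=1$ near $\partial\Omega$. We claim that
\begin{equation}\label{eq:test}
\int\varphi\,\big(\Psi'(v)\beta^2+\Psi''(v)|\nabla v|^2\big)\le2\int\varphi+\int\Psi(v)\Delta\varphi+C,
\end{equation}
where $C$ depends only on $\Omega$.

The function $h=\Psi(v)$, extended by zero where $q_0=0$, is smooth on $\overline\Omega$ away from the corners. By \eqref{eq:c3},
\[
\Delta h\ge\Psi'(v)\beta^2+\Psi''(v)|\nabla v|^2-2 .
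\]
Let $\mathbf n$ be the outer normal and $k_\partial$ the geodesic curvature of the boundary. Under either boundary condition, $\partial_{\mathbf n}q_0=-2k_\partial|\nabla u|^2$. Hence $\partial_{\mathbf n}h\le2|k_\partial|$. The integral $\int_{\partial\Omega}|k_\partial|$ is finite and scale invariant. If there are no corners, Green's formula now gives \eqref{eq:test}.

Near a corner, let $r$ be the Euclidean distance to it in fixed isothermal coordinates. Interior and boundary elliptic estimates at scale $r$ give $|u|+|\nabla u|\le C_ur^{-2}$. Thus $0\le h\le C_{u,\Psi}+4|\log r|$. Multiply $\varphi$ by
\[
\eta=\eta_0(\log r/\log\delta),
\]
where $\eta_0$ is a fixed smooth cutoff, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Since $\log r$ is harmonic, $\int|\Delta\eta|\le C/|\log\delta|$. Since the Euclidean normal derivative of $\log r$ is bounded on the two boundary arcs, $\int_{\partial\Omega}|\partial_{\mathbf n}\eta|\le C\delta/|\log\delta|$. Both integrals are conformally invariant, and both integrands are supported in $\{\delta^2\le r\le\delta\}$. So the additional terms in Green's formula satisfy
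\[
\limsup_{\delta\to0}\Big(\int h|\Delta\eta|+\int_{\partial\Omega}h|\partial_{\mathbf n}\eta|\Big)\le C,
\]
with $C$ independent of $u$, $\lambda$ and $\Psi$. Fatou's lemma gives \eqref{eq:test}.

Choose $\Psi_0$ as above with $\Psi_0(x)=x$ for $x\ge1$. Apply \eqref{eq:test} with $\Psi=\Psi_0(\,\cdot+l)$ and $\varphi=1-\chi^2$. We have $\int\Delta\varphi=0$, and $\Psi_0(v+l)-l\to v$ in $L^1_{\rm loc}$ as $l\to\infty$. Therefore
\begin{equation}\label{eq:vflux}
\int v\,\Delta(\chi^2)\le2\int(1-\chi^2)+C .
\end{equation}
The same choice of $\Psi$ with $\varphi=1$ gives $\int\beta^2\le C\lambda$.

Let $v_0$ be a median of $v$ on $\Omega$, and put $b=\operatorname{arsinh}(v-v_0)$. Apply \eqref{eq:test} with $\varphi=1$ and with $\Psi''(x)$ increasing to $\pi^{-1}(1+(x-v_0)^2)^{-1}$. This gives $\int|\nabla b|^2\le C\lambda$. The Dirichlet integral is scale invariant, and $b$ has median zero. By the Poincar\'e inequality on $(\Omega,g)$, the mean value of $|b|$ is $O(\sqrt\lambda)$.

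Since $|\nabla v|=\cosh b\,|\nabla b|$, the identity in \eqref{eq:c3} gives
\[
0\le\log(Q/q_0)\le2|b|+\beta^2+|\nabla b|^2 .
\]
So the mean value of $\log(Q/q_0)$ is $O(\sqrt\lambda)$, and
\[
\int\log(Q/q_0)\,|\Delta(\chi^2)|\le C_\chi\sqrt\lambda .
\]
Adding this to \eqref{eq:vflux} proves the lemma.
\end{proof}

\begin{proposition}\label{prop:int}
For every compact set $L\subset\Omega$,
\[
\int_L\J\le\lambda|\Omega|+C_L\sqrt\lambda .
\]
\end{proposition}

\begin{proof}
Take $\chi=1$ on $L$. We multiply \eqref{eq:c2} and \eqref{eq:c1} by $\chi^2$ and integrate by parts outside small discs around the zeros of $q$. By \eqref{eq:local}, as a disc shrinks, its boundary contributes nothing to the integral of $\chi^2\dv U$. It contributes $-2\pi(2\gamma-4)\chi^2\le0$ to the integral of $\chi^2\Delta\log Q$.

Thus \eqref{eq:c2} and Lemma \ref{lem:flux} give $\int\chi^2\sigma^2\le2I+C\lambda\le C_\chi\lambda$. By the Cauchy--Schwarz inequality, $\int\chi(1+\sigma)\le C_\chi\lambda$. Now \eqref{eq:c1} and Lemmas \ref{lem:symbol} and \ref{lem:flux} give
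\begin{align*}
\int\chi^2\J&\le\int\chi^2+MI+2\int\chi|\nabla\chi||U|+\frac C\lambda\int\chi^2(1+\sigma)\\
&\le\int\chi^2+2M\int(1-\chi^2)+C_\chi\sqrt\lambda .
\end{align*}
Since $2M<1$, the proposition follows.
\end{proof}

\subsection{Counting the nodal domains}
On a surface there are no linear functions, and in the Neumann case a maximum may lie on the boundary. We adapt the proof of \eqref{eq:abp} to deal with both points. As in \cite{Le}, a Sobolev inequality controls the exceptional nodal domains.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $T>0$ and $0<\varepsilon<1$. Constants $C_T$ below do not depend on $\varepsilon$.

\smallskip
\emph{A substitute for linear coordinates.}
In this paragraph we use the metric $g$. Cover all of $\Omega$, except for a set of area less than $\varepsilon/2$, by finitely many disjoint closed coordinate discs in $\Omega$. Choose them so that on each disc $g$ is within a factor $1+\varepsilon$ of the Euclidean metric. On each disc put
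\[
\Phi_0=\eta\cdot\big(\dist(x_1,\delta\mathbb Z),\ \dist(x_2,\delta\mathbb Z)\big),
\]
where $0\le\eta\le1$ is a smooth cutoff supported in the disc and equal to $1$ on a slightly smaller disc. Put $\Phi_0=0$ elsewhere. For small $\delta$, the map $\Phi_0$ is $2$-Lipschitz. Where $\eta=1$, and away from the lines $x_i\in\frac\delta2\mathbb Z$, it is locally a Euclidean isometry of the coordinates. So there is a finite disjoint union $L\subset\Omega$ of closed coordinate squares with the following properties:
\begin{itemize}
\item $\Omega\setminus L$ has area less than $\varepsilon$;
\item near each square, $\Phi_0$ is a smooth chart in which $g$ is within a factor $1+\varepsilon$ of the Euclidean metric.
\end{itemize}
Return to the metric $\lambda g$, and put $\Phi=\sqrt\lambda\,\Phi_0$. This map is again $2$-Lipschitz.

\smallskip
\emph{Most maxima lie in $L$.}
For a nodal domain $D$ put $u_D=|u|\mathbf 1_D$. This function belongs to $H^1(\Omega)\cap C(\overline\Omega)$, and to $H^1_0(\Omega)$ in the Dirichlet case. Hence $\eta^2u_D^l$ is an admissible test function in the eigenvalue equation for every Lipschitz function $\eta$ and every $l\ge1$. The Sobolev inequality $\|h\|_{L^4}\le C\|h\|_{H^1}$ holds on $(\Omega,\lambda g)$ uniformly for $\lambda\ge1$. Indeed, it follows by scaling from the inequality $\|h\|_{L^4}^2\le C\|h\|_{L^2}\|h\|_{H^1}$ on $(\Omega,g)$. Moser's iteration, as in the proof of \cite[Theorem 8.17]{GT}, therefore gives
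\begin{equation}\label{eq:moser}
u_D(x)^2\le C\int_{\mathbb B(x)\cap\Omega}u_D^2\qquad(x\in\overline\Omega),
\end{equation}
where $\mathbb B(x)$ is the ball of radius $1$ about $x$.

Let $|p|\le T$. For each $D$, choose a point $x_D\in\overline\Omega$ at which $u_D\exp(-p\cdot\Phi)$ is maximal. Then $u_D\le\exp(2T)\,u_D(x_D)$ on $\mathbb B(x_D)\cap\Omega$. By \eqref{eq:moser}, the set $D\cap\mathbb B(x_D)$ has area at least $1/C_T$. These sets are pairwise disjoint. For large $\lambda$, the points of $\Omega$ within distance $1$ of $\overline\Omega\setminus L$ form a set of area at most $2\varepsilon\lambda$. So $x_D\in L$ for all but at most $C_T\varepsilon\lambda$ nodal domains.

\smallskip
\emph{The area formula.}
On $L\cap\{u\ne0\}$, let $\Pi$ be the gradient of $\log|u|$, and $\widetilde H$ the Hessian of $-\log|u|$, both computed in the coordinates $\Phi$. Put
\[
L^*=\{x\in L:\ u(x)\ne0,\ |\Pi(x)|\le T,\ \widetilde H(x)\ge0\}.
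\]
If $x_D\in L$, then $x_D\in D\cap L^*$ and $\Pi(x_D)=p$. Thus every $p$ with $|p|\le T$ has at least $N(u)-C_T\varepsilon\lambda$ preimages in $L^*$. By the area formula,
\begin{equation}\label{eq:count}
\big(N(u)-C_T\varepsilon\lambda\big)\int_{|p|\le T}\rho\ \le\ \int_{L^*}\rho(\Pi)\det\widetilde H\;d\Phi_1\,d\Phi_2 .
\end{equation}
In the coordinates $\Phi$, the Christoffel symbols are $O_\varepsilon(\lambda^{-1/2})$. So on $L^*$ the entries of $H-\widetilde H$ tend to zero uniformly as $\lambda\to\infty$. Also $\operatorname{tr}H=1+|\nabla\log|u||^2\le C_T$ there. Since $\widetilde H\ge0$, it follows that $|\widetilde H|\le C_T$ on $L^*$ for large $\lambda$. The metric is within a factor $1+\varepsilon$ of the Euclidean one, and $\rho$ is locally Lipschitz. Hence, for large $\lambda$, the right side of \eqref{eq:count} is at most $\int_L(\J+C_T\varepsilon)$.

Proposition \ref{prop:int} now gives
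\[
\limsup_{\lambda\to\infty}\frac{N(u)}\lambda\le|\Omega|\Big(\int_{|p|\le T}\rho\Big)^{-1}+C_T\varepsilon .
\]
Let $\varepsilon\to0$ and then $T\to\infty$. By \eqref{eq:mass},
\[
\limsup_{j\to\infty}\frac{N(\phi_j)}{\lambda_j}\le\frac{|\Omega|}{2\pi^2}.
\]
Weyl's law $\lambda_j\sim4\pi j/|\Omega|$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} P. B\'erard and D. Meyer, \emph{In\'egalit\'es isop\'erim\'etriques et applications}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 513--541.

\bibitem{BNV} H. Berestycki, L. Nirenberg and S. R. S. Varadhan, \emph{The principal eigenvalue and maximum principle for second-order elliptic operators in general domains}, Comm. Pure Appl. Math. 47 (1994), 47--92.

\bibitem{BGS} G. Blum, S. Gnutzmann and U. Smilansky, \emph{Nodal domains statistics: a criterion for quantum chaos}, Phys. Rev. Lett. 88 (2002), 114101.

\bibitem{Bob} V. Bobkov, \emph{On exact Pleijel's constant for some domains}, Doc. Math. 23 (2018); arXiv:1802.04357.

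\bibitem{Bo} J. Bourgain, \emph{On Pleijel's nodal domain theorem}, Int. Math. Res. Not. (2015); arXiv:1308.4422.

\bibitem{Ca} X. Cabr\'e, \emph{Isoperimetric, Sobolev, and eigenvalue inequalities via the Alexandroff--Bakelman--Pucci method: a survey}, arXiv:1507.04563.

\bibitem{Ch} S.-Y. Cheng, \emph{Eigenfunctions and nodal sets}, Comment. Math. Helv. 51 (1976), 43--55.

\bibitem{DFV} N. De Ponti, S. Farinelli and I. Y. Violo, \emph{Pleijel nodal domain theorem in non-smooth setting}, arXiv:2307.13983.

\bibitem{Dong} R.-T. Dong, \emph{Nodal sets of eigenfunctions on Riemann surfaces}, J. Differential Geom. 36 (1992), 493--506.

\bibitem{Don} H. Donnelly, \emph{Counting nodal domains in Riemannian manifolds}, Ann. Global Anal. Geom. 46 (2014), 57--61.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

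\bibitem{HS} A. Hassannezhad and D. Sher, \emph{On Pleijel's nodal domain theorem for the Robin problem}, arXiv:2303.08094.

\bibitem{HH} B. Helffer and T. Hoffmann-Ostenhof, \emph{A review on large $k$ minimal spectral $k$-partitions and Pleijel's theorem}, arXiv:1509.04501.

\bibitem{Ju} J. Jung, \emph{Bounding the number of nodal domains of eigenfunctions without singular points on the square}, arXiv:1712.09457.

\bibitem{Le} C. L\'ena, \emph{Pleijel's nodal domain theorem for Neumann and Robin eigenfunctions}, arXiv:1609.02331.

\bibitem{Li} Y. Li, \emph{A proof of the polygonal Faber--Krahn inequality}, arXiv:2611.27968.

\bibitem{Pe} J. Peetre, \emph{A generalization of Courant's nodal domain theorem}, Math. Scand. 5 (1957), 15--20.

\bibitem{Pl} \AA. Pleijel, \emph{Remarks on Courant's nodal line theorem}, Comm. Pure Appl. Math. 9 (1956), 543--550.

\bibitem{Po} I. Polterovich, \emph{Pleijel's nodal domain theorem for free membranes}, Proc. Amer. Math. Soc. 137 (2009), 1021--1024.

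\bibitem{PS} G. P\'olya and G. Szeg\H{o}, \emph{Isoperimetric Inequalities in Mathematical Physics}, Princeton University Press, 1951.

\bibitem{St} S. Steinerberger, \emph{A geometric uncertainty principle with an application to Pleijel's estimate}, Ann. Henri Poincar\'e 15 (2014); arXiv:1306.3103.

\end{thebibliography}
\end{document}
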